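\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title{A Mirror Theorem for the Moduli Space of Stable Pointed Rational Curves}
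\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a mirror formula for the genus-zero Gromov-Witten invariants of the target $\Mbar_{0,n}$, for every $n$ and every curve class. It consists of one hypergeometric series, with a factor for each $2$-connected subgraph of a complete graph. The full descendant $J$-function is obtained from this series by inverting a mirror map and extracting a coefficient. The same formula holds for every projective wonderful model of a subspace arrangement, and it defines a quantum product on the Chow ring of any loopless matroid.
\end{abstract}

\keywords{mirror theorem, I-function, moduli of pointed rational curves, wonderful models, matroids}
\subjclass[2020]{14N35, 14H10, 14N20, 05B35}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The moduli spaces $\Mbar_{0,n}$ govern the genus-zero Gromov-Witten theory of every smooth projective variety. They are also smooth projective varieties, so they have Gromov-Witten invariants of their own. Manin and Smirnov \cite{MS} proposed to compute these invariants, and did so for the classes of boundary curves. This paper gives a mirror formula for all curve classes and all descendant insertions. We view $\Mbar_{0,n}$ as a wonderful model in the sense of De Concini and Procesi \cite{DP}, and the formula applies to every projective wonderful model.

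\subsection{Statement of the main result}\label{sec:statement}
Let $E$ be a finite set and let $L\subset\CC^E$ be a subspace of dimension at least $2$ that lies in no coordinate hyperplane. For $S\subseteq E$, let $\langle S\rangle\subseteq L^*$ be the span of the coordinate functions indexed by $S$, and put
\[
\rk(S)=\dim\langle S\rangle,\qquad \nu(S)=|S|-\rk(S).
\]
A \textit{circuit} is a minimal subset on which $\nu$ is positive. Fix a family $\cB$ of nonempty subsets of $E$ with the following properties.
\begin{itemize}
\item[(B1)] $\cB$ contains $E$, all singletons, and all circuits.
\item[(B2)] If two members of $\cB$ intersect, then their union is in $\cB$.
\item[(B3)] The subspaces $\langle S\rangle$ with $S\in\cB$ and $\rk(S)\geq2$ form a \textit{building set}. This means that any sum of some of them is the direct sum of the maximal ones that it contains.
\end{itemize}
Let $X$ be the closure of the torus $(\CC^*)^E/\CC^*$ in $\prod_{S\in\cB}\PP(\CC^S)$, and let
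\[
i:W\hookrightarrow X
\]
be the closure of the intersection of this torus with $\PP(L)$. Then $X$ is a smooth projective toric variety, and $W$ is the wonderful model of the building set in (B3).

For the main example, let $n\geq 4$, let $E$ be the set of edges of the complete graph on $n-1$ vertices, and let $L$ be the space of vectors $(y_a-y_b)_{a<b}$. Let $\cB$ consist of the single edges and the edge sets of $2$-connected subgraphs. Then $\nu(S)$ is the first Betti number of the subgraph $S$, and $W=\Mbar_{0,n}$ by \cite[Sec~4.3]{DP}.

The toric divisors $D_S$ of $X$ are indexed by $S\in\cB^\circ:=\cB\setminus\{E\}$. Let $x_S$ be the class of $D_S$, let $h$ be the pullback of the hyperplane class of $\PP(\CC^E)$, and define
\begin{equation}\label{eq:hS}
h_S=h-\sum_{S'\in\cB^\circ,\ S'\supseteq S}x_{S'}.
\end{equation}
For $\rho\in H^2(X,\ZZ)$ and $\beta\in H_2(X,\ZZ)$, write
\[
[\rho]_\beta=\frac{\prod_{k=-\infty}^{\beta(\rho)}\big(1+\epsilon(\rho+kz)\big)}{\prod_{k=-\infty}^{0}\big(1+\epsilon(\rho+kz)\big)}.
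\]
This expression and its inverse are always expanded as power series in $\epsilon$. We define
\begin{equation}\label{eq:Ibeta}
I_\beta=[h]_\beta^{\,\nu(E)}\prod_{S\in\cB^\circ}\frac{\prod_{k=-\infty}^{0}(x_S+kz)}{\prod_{k=-\infty}^{\beta(x_S)}(x_S+kz)}\left(\frac{[h_S]_\beta}{[h_S+x_S]_\beta}\right)^{\nu(S)}
\end{equation}
and
\begin{equation}\label{eq:d}
d(\beta)=\nu(E)\beta(h)-\sum_{S\in\cB^\circ}\nu(S)\beta(x_S).
\end{equation}

Choose monomials in the $x_S$ that form a basis of $H^*(X)$. In this basis an element $\bp\in H^*(X)[z]$ becomes a polynomial $\bp(x,z)$, and we write $\bp(x+\beta z,z)$ for the result of replacing each $x_S$ by $x_S+\beta(x_S)z$. The \textit{$I$-function} and the \textit{mirror map} are
\begin{equation}\label{eq:I}
I(\bp)=z\sum_{\beta}q^\beta\exp\big(\bp(x+\beta z,z)/z\big)\,I_\beta,
\qquad\qquad \mu(\bp)=[I(\bp)]_+-z.
\end{equation}
Here $\beta$ runs over the effective classes of $X$, and $[\ \cdot\ ]_+$ keeps the nonnegative powers of $z$. The map $\mu$ is formally invertible (Section \ref{sec:interpret}).

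On the other side, the descendant $J$-function of $W$ is
\begin{equation}\label{eq:JW}
J^W(\bt)=\sum_\beta q^\beta J^W_\beta(\bt)=z+\bt(z)+\sum_{\beta,k}\frac{q^\beta}{k!}(ev_0)_*\left(\frac{\prod_{j=1}^k ev_j^*\bt(-\psi_j)}{z-\psi_0}\cap[\Mbar_{0,1+k}(W,\beta)]^{\vir}\right).
\end{equation}
It records every genus-zero descendant invariant of $W$. The map $i^*$ is surjective on cohomology and $i_*$ is injective on $H_2$ (Section \ref{sec:cohomology}), so we name insertions and curve classes of $W$ by those of $X$.

\begin{theorem}\label{thm:main}
Let $\bt\in H^*(X)[z]$ have independent formal variables as its coefficients, and write
\[
I(\mu^{-1}(\bt))=\sum_\beta q^\beta K_\beta(\bt).
\]
Then $K_\beta(\bt)$ is a polynomial in $\epsilon$ of degree at most $d(\beta)$, and
\begin{equation}\label{eq:main}
J^W_\beta(i^*\bt)=i^*\Big(\text{coefficient of }\epsilon^{d(\beta)}\text{ in }K_\beta(\bt)\Big).
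\end{equation}
\end{theorem}

As with other mirror theorems that assume no positivity of the anticanonical class, the mirror map is in general nontrivial. The theorem is therefore a closed formula for a parametrization of the $J$-function, and an individual invariant is read off from it by a finite series inversion. We treat only genus zero.

Besides \cite{MS}, two earlier results are close to Theorem \ref{thm:main}. Ranganathan and Usatine \cite{RU}, working inside the permutohedral variety, showed that the quantum cohomology of the wonderful model of a hyperplane arrangement depends only on its matroid, and they defined virtual classes for all matroids. Iritani's theorem \cite{Iri} reconstructs the quantum cohomology of a blowup from that of the base and the center, so it determines the invariants of $W$ by a recursion over all the blowups that produce $W$. To our knowledge, no hypergeometric formula was known for $\Mbar_{0,n}$ with $n$ arbitrary.

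The proof presents $W$ as the zero locus of a globally generated vector bundle $\cQ$ on $X$. When $X$ is the permutohedral variety, this presentation is due to Berget, Eur, Spink, and Tseng \cite[Sec~7]{BEST}; it produces the maximal wonderful model rather than $\Mbar_{0,n}$. We extend it to all building sets and write the $K$-class of $\cQ$ as an explicit combination of line bundles (Proposition \ref{prop:bundle}). The remaining tools are the toric mirror theorem \cite{Giv98,CCIT15}, quantum Riemann-Roch \cite{CG}, and the big $I$-functions of \cite{CK,Giv16}.

\subsection{Extensions and applications}
Theorem \ref{thm:main} covers the projective wonderful model of any subspace arrangement (Corollary \ref{cor:subspace}). For $\Mbar_{0,n}$ it determines the Gromov-Witten correspondences studied in \cite{MS} (Corollary \ref{cor:correspondences}).

The series \eqref{eq:I} uses only the function $\nu$, so it can be written down for a matroid that is not realizable. We show that the degree bound in Theorem \ref{thm:main} still holds, and that the leading coefficients define an associative quantum product on the Chow ring of the matroid (Theorem \ref{thm:matroid}).

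\subsection{Conventions and notation}
Varieties are complex, cohomology has rational coefficients unless we indicate otherwise, and $\PP(V)$ is the space of lines in $V$. The torus $T=(\CC^*)^E$ has coordinates $t_e$, and $\chi_e$ is its character $t_e^{-1}$.

Let $R$ be the ring of power series over $\QQ$ in the $q^\beta$ with $\beta$ effective, in $\epsilon$, and in finitely many auxiliary variables. Let $\fm$ be its maximal ideal. All our series lie in the $\fm$-adic completion of $H^*(X)[z,z^{-1}]\otimes R$, and the arguments $\bp$ and $\bt$ lie in the completion of $H^*(X)[z]\otimes\fm$. Sums over moduli spaces omit the unstable cases.

\subsection{Organization of the paper}
Section 2 describes the toric variety $X$, and Section 3 collects the facts about twisted invariants that we use. We construct the bundle $\cQ$ in Section 4 and prove Theorem \ref{thm:main} in Section 5. Section 6 contains the extensions and an example.

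\section{Some toric geometry of building sets}

\subsection{Trees and charts}\label{sec:trees}
By (B1) and (B2), the maximal members of $\cB$ contained in a subset $S\subseteq E$ partition $S$. We call them the \textit{blocks} of $S$. A \textit{$\cB$-tree} is a rooted tree with vertex set $E$ built as follows. Choose a root $e\in E$, choose one child of $e$ in each block of $E\setminus\{e\}$, and repeat inside each block with the chosen child as its root.

In a $\cB$-tree, let $S_e\in\cB$ be the set consisting of $e$ and its descendants, and let $p(e)$ be the parent of $e$. The blocks of $S_e\setminus\{e\}$ are the sets $S_f$ for the children $f$ of $e$. If $S\in\cB$ and $S_e$ is the smallest of these sets containing $S$, then $e\in S$, since otherwise $S$ would lie in a block of $S_e\setminus\{e\}$. We write $e=\tp(S)$.

We use the following description of $X$; see \cite{DP}, \cite[Sec~3]{FS}, and \cite[Sec~7]{Pos}. It is the smooth projective toric variety of the Minkowski sum of the simplices on the sets $S\in\cB$. Its $T$-fixed points correspond to the $\cB$-trees. The invariant chart around a fixed point has coordinates
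\begin{equation}\label{eq:chart}
u_e=t_e/t_{p(e)}\qquad(e\text{ not the root}),
\end{equation}
and $u_e=0$ is the equation of $D_{S_e}$. No other toric divisor meets this chart.

\subsection{Line bundles and cohomology}\label{sec:cohomology}
For $S\in\cB$, let $A_S$ be the pullback of $\OO(1)$ from $\PP(\CC^S)$, with its natural $T$-linearization. On the chart \eqref{eq:chart} it is generated by $t_{\tp(S)}$. The ratio $t_{\tp(S)}/t_{\tp(E)}$ is the product of those $u_e$ for which $S_e\supseteq S$. Hence $c_1(A_S)$ is the class $h_S$ of \eqref{eq:hS}.

At the fixed point of a tree, the fiber of $A_S$ has character $\chi_{\tp(S)}$. The fiber of $\OO(D_S)$ has character $t_e/t_{p(e)}$ if $S=S_e$, and is trivial if $S$ is not of this form. So for $S\in\cB^\circ$ we have
\begin{equation}\label{eq:difference}
\big([A_S]-[A_S(D_S)]\big)\big|_{\text{fixed point}}=
\begin{cases}\chi_e-\chi_{p(e)}&\text{if }S=S_e,\\ 0&\text{otherwise.}\end{cases}
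\end{equation}

The ring $H^*(X)$ is generated by $h$ and the $x_S$. The relations say that $h_{\{e\}}=0$ for every $e$, and that $x_{S_1}\cdots x_{S_k}=0$ unless $S_1,\ldots,S_k$ all occur among the sets $S_e$ of a single tree.

The ring $H^*(W,\ZZ)$ is torsion free and is generated by the classes $i^*h_S$ \cite[Sec~5]{DP}. This is the only consequence of (B3) that we use. It shows that $i^*$ is surjective. By duality, $i_*$ is injective on $H^*(W)$ and on $H_2(W,\ZZ)$.

\subsection{Dependent vertices}
Call a vertex $e$ of a $\cB$-tree \textit{dependent} if it lies in a circuit contained in $S_e$.

\begin{lemma}\label{lem:dependent}
The integer $\nu(S_e)-\sum_{p(f)=e}\nu(S_f)$ is $1$ if $e$ is dependent and $0$ otherwise. In particular, every $\cB$-tree has $\nu(E)$ dependent vertices.
\end{lemma}
\begin{proof}
Circuits belong to $\cB$, so each circuit in $S_e\setminus\{e\}$ lies in one block $S_f$. A union of independent subsets of the blocks is therefore independent, and $\nu(S_e\setminus\{e\})=\sum_{p(f)=e}\nu(S_f)$. Adding $e$ raises $\nu$ by $1$ if $e$ lies in a circuit of $S_e$, and leaves it unchanged otherwise. Summing over $e$ gives the last statement.
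\end{proof}

\section{The twisted $J$-function}

\subsection{Definition}
Let $\cF\in K(X)$, and write $c_\epsilon=\sum_j\epsilon^jc_j$ for the Chern polynomial. Over $\Mbar_{0,1+k}(X,\beta)$, let $\pi$ be the universal curve, $f$ the universal map, and $\sigma_0$ the section of the marking $0$. Put
\[
\cF'=R\pi_*\big(f^*\cF\otimes\OO(-\sigma_0)\big).
\]
This class has rank $\beta(c_1(\cF))$. The \textit{twisted $J$-function} is
\begin{equation}\label{eq:Jtw}
J^{\cF}(\bt)=z+\bt(z)+\sum_{\beta,k}\frac{q^\beta}{k!}(ev_0)_*\left(\frac{c_\epsilon(\cF')\prod_{j=1}^k ev_j^*\bt(-\psi_j)}{z-\psi_0}\cap[\Mbar_{0,1+k}(X,\beta)]^{\vir}\right).
\end{equation}
Let $\cL^{\cF}$ be the set of its values, and put $\cL=\cL^0$. Up to the sign of $z$, this is the Lagrangian cone of the $(c_\epsilon,\cF)$-twisted theory. A point $F$ of the cone is determined by its nonnegative part:
\begin{equation}\label{eq:graph}
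F=J^{\cF}([F]_+-z)\qquad\text{for }F\in\cL^{\cF}.
\end{equation}

\subsection{Three facts about the cone}
The first is the toric mirror theorem, which holds for every smooth projective toric variety.

\begin{theorem}[\cite{Giv98,CCIT15}]\label{thm:toric}
The cone $\cL$ contains the series
\[
I^X=z\sum_\beta q^\beta\prod_{S\in\cB^\circ}\frac{\prod_{k=-\infty}^{0}(x_S+kz)}{\prod_{k=-\infty}^{\beta(x_S)}(x_S+kz)}.
\]
\end{theorem}

The second is quantum Riemann-Roch in genus zero. Define the Bernoulli numbers by $y/(e^y-1)=\sum B_my^m/m!$, and set
\[
G(\rho,z)=-\frac1z\int_0^\rho\log(1+\epsilon y)\,dy+\sum_{m\geq1}\frac{B_m}{m!}\left(-z\frac{d}{d\rho}\right)^{m-1}\log(1+\epsilon\rho).
\]
Then $zG\in\epsilon\,\QQ[\rho,z][[\epsilon]]$. The identity $(1-e^y)/(e^{-y}-1)=e^y$, applied to $y=z\,d/d\rho$, gives
$G(\rho,z)-G(\rho+z,z)=\log(1+\epsilon(\rho+z))$. Hence
\begin{equation}\label{eq:G}
\exp\big(G(\rho,z)-G(\rho+\beta(\rho)z,z)\big)=[\rho]_\beta.
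\end{equation}

\begin{theorem}[\cite{CG}]\label{thm:qrr}
Suppose $\cF=\sum_jm_j[\cF_j]$, where $m_j\in\ZZ$ and $\cF_j$ is a line bundle with first Chern class $\rho_j$. Then
\[
\cL^{\cF}=\exp\Big(\sum_jm_jG(\rho_j,z)\Big)\cdot\cL.
\]
\end{theorem}
We have used the normalization of \cite[Sec~4]{CCIT09}. The multiplier depends only on the Chern character of $\cF$. For Theorem \ref{thm:main} we need only the case where $\cF$ is the class of a vector bundle. A difference of two bundles, needed in Section \ref{sec:matroids}, is covered by the version of the theorem with several twistings in \cite{Ton}.

The third fact is the flow that underlies the big $I$-functions of \cite{CK,Giv16}. We recall its proof because we allow the exponent to depend on $z$.

\begin{lemma}\label{lem:flow}
Let $\Phi(x,z)$ lie in the completion of $\QQ[x,z]\otimes\fm$, and assume that it does not involve $q$. If $\sum q^\beta F_\beta$ lies in $\cL$, then so does $\sum q^\beta\exp(\Phi(x+\beta z,z)/z)F_\beta$.
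\end{lemma}
\begin{proof}
Let $\nabla_S$ multiply the coefficient of $q^\beta$ by $x_S+\beta(x_S)z$. The tangent space to $\cL$ at a point $F$ contains $F/z$, and it is stable under $z$ and under the $\nabla_S$ \cite{Giv04,Giv16}. So the operator $A=\Phi(\nabla,z)/z$ sends every point of $\cL$ to a tangent vector at that point.

Let $F$ be the given point and put $F_s=e^{sA}F$. Let $g_s$ be the point of $\cL$ with $[g_s]_+=[F_s]_+$, and let $\delta_s=F_s-g_s$. For a series $v$, let $P_s(v)$ be the tangent vector at $g_s$ whose nonnegative part is $[v]_+$. Then
\[
\frac{dg_s}{ds}=P_s(AF_s)=Ag_s+P_s(A\delta_s),\qquad\text{so}\qquad\frac{d\delta_s}{ds}=A\delta_s-P_s(A\delta_s).
\]
We have $\delta_0=0$, and $A$ raises the $\fm$-adic order. By induction on that order, $\delta_s=0$. Now take $s=1$.
\end{proof}

\subsection{Interpreting the mirror map}\label{sec:interpret}
Since $I_0=1$, the term $\beta=0$ of $I(\bp)$ is $ze^{\bp/z}$. So every term of $\mu(\bp)-\bp$ is at least quadratic in $\bp$ or is divisible by some $q^\beta$ with $\beta\neq0$. The map $\bp\mapsto\bt+\bp-\mu(\bp)$ is therefore an $\fm$-adic contraction. Its unique fixed point is $\mu^{-1}(\bt)$, and it is the limit of the sequence
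\begin{equation}\label{eq:iterate}
\bp_0=0,\qquad \bp_{j+1}=\bt+\bp_j-\mu(\bp_j).
\end{equation}
Each coefficient stabilizes after finitely many steps. Note that $\mu^{-1}(\bt)$ depends on $\epsilon$, and that the coefficient in \eqref{eq:main} is extracted after this substitution.

\section{Realize the wonderful model as a zero locus}

\subsection{The bundle and its class}
This section proves the following statement, which contains all the geometry behind Theorem \ref{thm:main}.

\begin{proposition}\label{prop:bundle}
There is a $T$-equivariant vector bundle $\cQ$ of rank $\nu(E)$ on $X$ with the following properties.
\begin{enumerate}
\item It is globally generated.
\item It has a section, transverse to the zero section, whose zero locus is $W$.
\item In the $T$-equivariant $K$-theory of $X$ we have
\begin{equation}\label{eq:Kclass}
[\cQ]=\nu(E)[A_E]+\sum_{S\in\cB^\circ}\nu(S)\big([A_S]-[A_S(D_S)]\big).
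\end{equation}
\end{enumerate}
In particular, $\beta(c_1(\cQ))$ is the integer $d(\beta)$ of \eqref{eq:d}.
\end{proposition}

\subsection{Construct the bundle}
Let
\[
N=\Big\{a\in\CC^E \;\Big|\; \sum_fa_fy_f=0\text{ for all }y\in L\Big\}
\]
be the space of linear relations among the coordinates on $L$. It has dimension $\nu(E)$. Over the open torus of $X$, the subspaces $tN=\{(t_fa_f)_f\mid a\in N\}$ form a subbundle of the trivial bundle with fiber $\CC^E$.

\begin{lemma}\label{lem:extend}
This subbundle extends to a $T$-invariant subbundle $\cR\subset\OO_X^{\oplus E}$. At the fixed point of a tree, the fiber of $\cR$ is spanned by the coordinate vectors of the dependent vertices.
\end{lemma}
\begin{proof}
An extension is unique if it exists, so we may work on the chart \eqref{eq:chart}. For each dependent vertex $e$, choose a circuit in $S_e$ that contains $e$. It supports a relation $a^e\in N$, which we scale so that $a^e_e=1$. Define
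\[
v_e=(a^e_f\,t_f/t_e)_{f\in E}.
\]
If $f\neq e$ and $a^e_f\neq0$, then $f$ is a descendant of $e$, so $t_f/t_e$ is a nonconstant monomial in the coordinates \eqref{eq:chart}. Thus $v_e$ is regular on the chart, and its value at the fixed point is the coordinate vector of $e$.

Order $E$ so that ancestors precede descendants. The square matrix formed by the dependent coordinates of the vectors $v_e$ is then unitriangular. So these vectors are linearly independent at every point of the chart. Over the open torus they lie in $tN$, and by Lemma \ref{lem:dependent} there are $\nu(E)$ of them. Hence they span the required extension. It is $T$-invariant because its restriction to the open torus is.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bundle}}
Put $\cQ=\cR^\vee$. This is a quotient of a trivial bundle, which proves (1). Explicitly, it is generated by the sections $s_c$, for $c\in\CC^E$, obtained by restricting the linear form $y\mapsto\sum c_ey_e$ to $\cR$.

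For (2), let $s=s_{(1,\ldots,1)}$. At a point $t$ of the open torus, $s$ vanishes exactly when $\sum a_ft_f=0$ for all $a\in N$, that is, when $t\in L$. By Bertini's theorem, for general $c$ the restriction of $s_c$ to each of the finitely many $T$-orbits is transverse to the zero section. A general $c$ has no zero entry, so $s_c$ is a $T$-translate of $s$. Therefore $s$ has the same transversality property. Its zero locus is smooth of codimension $\nu(E)$, and it meets each orbit in codimension $\nu(E)$ or not at all. So no component lies in the toric boundary, and the zero locus is $W$.

For (3), the equivariant $K$-theory of a smooth projective toric variety injects into that of its fixed points. By \eqref{eq:difference}, the right side of \eqref{eq:Kclass} restricts at the fixed point of a tree with root $r$ to
\begin{equation}\label{eq:restriction}
\nu(E)\chi_r+\sum_{e\neq r}\nu(S_e)(\chi_e-\chi_{p(e)})
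=\sum_{e\in E}\Big(\nu(S_e)-\sum_{p(f)=e}\nu(S_f)\Big)\chi_e
=\sum_{e\text{ dependent}}\chi_e.
\end{equation}
The last equality is Lemma \ref{lem:dependent}. By Lemma \ref{lem:extend}, this sum is the character of the fiber of $\cQ$. \qed

\section{Compute the $J$-function}

\subsection{The twisted mirror formula}
Let $\cQ$ denote the $K$-class \eqref{eq:Kclass}.

\begin{proposition}\label{prop:twisted}
For every $\bp$ we have $I(\bp)=J^{\cQ}(\mu(\bp))$.
\end{proposition}
\begin{proof}
Modulo any power of $\fm$, the series $\bp$ is a polynomial in $z$. Both sides commute with substituting elements of $\fm$ for its coefficients. So we may assume that these coefficients are independent variables, and in particular that $\bp$ does not involve $q$.

Write \eqref{eq:Kclass} as $\sum_jm_j[\cF_j]$ with the $\cF_j$ line bundles, and express each $\rho_j=c_1(\cF_j)$ as a linear form in the $x_S$. Apply Lemma \ref{lem:flow} to the point $I^X$ of Theorem \ref{thm:toric}, with
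\[
\Phi=\bp(x,z)-z\sum_jm_jG(\rho_j,z).
\]
Then multiply the result by $\exp(\sum_jm_jG(\rho_j,z))$. By Theorem \ref{thm:qrr} we obtain a point of $\cL^{\cQ}$. By \eqref{eq:G}, its coefficient of $q^\beta$ is the coefficient of $q^\beta$ in $I^X$ times
\[
\exp\big(\bp(x+\beta z,z)/z\big)\prod_j[\rho_j]_\beta^{m_j}
=\exp\big(\bp(x+\beta z,z)/z\big)\,[h]_\beta^{\nu(E)}\prod_{S\in\cB^\circ}\left(\frac{[h_S]_\beta}{[h_S+x_S]_\beta}\right)^{\nu(S)}.
\]
This point is $I(\bp)$, and the proposition follows from \eqref{eq:graph}.
\end{proof}

\subsection{Proof of the main theorem}
By Proposition \ref{prop:twisted}, $K_\beta(\bt)$ is the coefficient of $q^\beta$ in $J^{\cQ}(\bt)$.

Let $f:C\to X$ be a genus-zero stable map with marking $y_0$. The bundle $f^*\cQ(-y_0)$ is a quotient of a sum of copies of $\OO_C(-y_0)$, so its first cohomology vanishes. Hence $\cQ'$ is a vector bundle of rank $d(\beta)$, and there is an exact sequence of vector bundles
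\begin{equation}\label{eq:sequence}
0\to\cQ'\to\pi_*f^*\cQ\to ev_0^*\cQ\to0.
\end{equation}
It follows that $K_\beta(\bt)$ is a polynomial in $\epsilon$ of degree at most $d(\beta)$. Let $\kappa_\beta$ be its coefficient of $\epsilon^{d(\beta)}$. This is given by \eqref{eq:Jtw} with the Euler class $e(\cQ')$ in place of $c_\epsilon(\cQ')$.

By Proposition \ref{prop:bundle}, $W$ is the transverse zero locus of a section of the convex bundle $\cQ$. In this situation the theorem of Kim, Kresch, and Pantev \cite{KKP} says that the virtual classes of $\Mbar_{0,1+k}(W,\gamma)$, summed over the $\gamma$ with $i_*\gamma=\beta$, push forward to
\[
e(\pi_*f^*\cQ)\cap[\Mbar_{0,1+k}(X,\beta)]^{\vir}.
\]
By Section \ref{sec:cohomology} there is at most one such $\gamma$. The inclusion of moduli spaces respects evaluation maps and cotangent lines. So \eqref{eq:sequence} and the projection formula give
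\[
i_*J^W_\beta(i^*\bt)=e(\cQ)\,\kappa_\beta=i_*i^*\kappa_\beta.
\]
Since $i_*$ is injective, this proves \eqref{eq:main}. \qed

\section{Extensions and applications}

\subsection{Subspace arrangements}
Let $L$ be a vector space of dimension at least $2$, and let $\cG$ be a finite building set of subspaces of $L^*$ with $L^*\in\cG$. Its projective wonderful model is the closure of the image of the rational map $\PP(L)\dashrightarrow\prod_{A\in\cG}\PP(A^*)$. Members of dimension $1$ do not affect the model, so we discard them.

\begin{corollary}\label{cor:subspace}
Every projective wonderful model is of the form $W$ in Section \ref{sec:statement}. Hence Theorem \ref{thm:main} computes its descendant $J$-function.
\end{corollary}
\begin{proof}
Choose a general basis $E_A$ of each $A\in\cG$, and let $E$ be the disjoint union of these bases. This embeds $L$ in $\CC^E$. Let $\cB$ consist of the singletons and the sets $S$ with $\langle S\rangle\in\cG$. Then (B3) holds. If two members of a building set intersect nontrivially, they lie in the same summand of their sum, so the sum is again a member. This gives (B2).

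For (B1), let $C$ be a circuit and let $e\in C\cap E_A$. The vector $e$ is general in $A$ and lies in $\langle C\setminus\{e\}\rangle$, so $A\subseteq\langle C\rangle$. Thus $\langle C\rangle$ is a sum of members of $\cG$. It is then a direct sum of members of $\cG$, and each element of $C$ lies in one summand. The relation supported on $C$ splits along these summands. By minimality of $C$ there is only one summand, so $C\in\cB$.
\end{proof}

\subsection{Gromov-Witten correspondences}
The problem in \cite{MS} is phrased in terms of the pushforward of $[\Mbar_{0,k}(W,\beta)]^{\vir}$ to the rational Chow group of $W^k\times\Mbar_{0,k}$.

\begin{corollary}\label{cor:correspondences}
For $W=\Mbar_{0,n}$, Theorem \ref{thm:main} determines these classes for all $\beta$ and all $k\geq3$.
\end{corollary}
\begin{proof}
By \cite{Keel}, the Chow ring of $W^k\times\Mbar_{0,k}$ is the tensor product of the cohomology rings of its factors, and $H^*(\Mbar_{0,k})$ is spanned by boundary strata. So the class is determined by its pairings with products of classes on $W$ and boundary strata. The splitting axiom \cite{KM} writes each pairing as a finite sum of products of primary invariants of $W$.
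\end{proof}

\subsection{Matroids}\label{sec:matroids}
Let $M$ be a loopless matroid on $E$, not necessarily realizable. Put $\nu(S)=|S|-\rk_M(S)$, and let $\cB$ satisfy (B1) and (B2). Lemma \ref{lem:dependent} holds with the same proof. We define an equivariant $K$-class $\cQ$ by \eqref{eq:Kclass}. Equation \eqref{eq:re striction} and Proposition \ref{prop:twisted} do not use a realization, so they remain valid.

By \eqref{eq:restriction}, the Chern classes of $\cQ$ vanish above degree $\nu(E)$. Set
\[
A^*(M,\cB)=H^*(X)\big/\operatorname{Ann}\big(c_{\nu(E)}(\cQ)\big),\qquad(a,b)=\int_Xa\,b\,c_{\nu(E)}(\cQ).
\]
When $\cB$ consists of all nonempty subsets, $\cQ$ is the tautological quotient class of \cite{BEST}, and its top Chern class is the Bergman class of $M$ \cite[Sec~7]{BEST}. By Poincar\'e duality \cite{AHK}, the ring $A^*(M,\cB)$ is then the Chow ring of $M$.

We no longer have a globally generated bundle. The next lemma takes its place.

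\begin{lemma}\label{lem:convex}
Let $C\subset X$ be a $T$-invariant irreducible curve. Then $\cQ|_C$ is a sum of classes of equivariant line bundles of degree $0$ or $1$.
\end{lemma}
\begin{proof}
A weight vector $w\in\mathbb{R}^E$ lies in the interior of the cone of a tree when $w_e>w_{p(e)}$ for every $e$ other than the root. In this case $\tp(S)$ is the element of least weight in $S$, for each $S\in\cB$. So $e$ is dependent exactly when it has the least weight in some circuit. By the greedy algorithm, the dependent vertices form the unique basis of least weight of the dual matroid $M^*$. Thus the fan of $X$ refines the normal fan of the base polytope of $M^*$.

The two fixed points of $C$ therefore give either one vertex of this polytope or the two ends of an edge. In the first case, \eqref{eq:restriction} shows that $\cQ|_C$ is a sum of characters.

In the second case, the two bases differ by exchanging an element $e$ for an element $f$ \cite{GGMS}. The wall between the two cones lies in $w_e=w_f$, and $w_e<w_f$ on the side whose basis contains $e$. So $[t_e:t_f]$ is an isomorphism $C\to\PP^1$. The bundle $\OO(1)$ has character $\chi_e$ at the fixed point on that side and $\chi_f$ at the other. By \eqref{eq:restriction}, $\cQ|_C$ is $[\OO(1)]$ plus a sum of characters.
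\end{proof}

For $a,b\in H^*(X)$ and a formal parameter $\tau\in H^*(X)$, define
\begin{equation}\label{eq:product}
a\star_\tau b=\sum_{\beta,k}\frac{q^\beta}{k!}(ev_0)_*\Big(c_{d(\beta)}(\cQ')\,ev_1^*a\;ev_2^*b\prod_{j=3}^{k+2}ev_j^*\tau\cap[\Mbar_{0,k+3}(X,\beta)]^{\vir}\Big).
\end{equation}

\begin{theorem}\label{thm:matroid}
For every loopless matroid $M$, the coefficient $K_\beta(\bt)$ in Theorem \ref{thm:main} is a polynomial in $\epsilon$ of degree at most $d(\beta)$. The product \eqref{eq:product} descends to a commutative, associative, unital product on $A^*(M,\cB)$ for which $(a\star_\tau b,c)$ is symmetric. It depends only on the image of $\tau$ in $A^*(M,\cB)$. In the setting of Theorem \ref{thm:main} it is the big quantum product of $W$.
\end{theorem}
\begin{proof}
We first show that, for $j>d(\beta)$, the integral of $c_j(\cQ')$ against any evaluation and cotangent classes is zero. Lift all classes equivariantly and apply virtual localization \cite{GP}. It suffices to show that the equivariant class $c_j(\cQ')$ vanishes on each fixed locus.

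Let $f:C\to X$ be a fixed stable map. For each irreducible component $C_v$, let $y_v$ be its special point nearest to the marking $y_0$. Since $C$ is a tree, we have an equality of $K$-classes
\[
R\Gamma\big(C,f^*\cQ(-y_0)\big)=\sum_vR\Gamma\big(C_v,f^*\cQ(-y_v)\big).
\]
Contracted components contribute zero, and this holds also in families. Every other component covers an invariant curve. By Lemma \ref{lem:convex}, its contribution is a sum of characters with nonnegative multiplicities. So on the fixed locus $\cQ'$ has the rational Chern classes of a representation of dimension $d(\beta)$, as required.

With Proposition \ref{prop:twisted}, this proves the bound on the degree of $K_\beta(\bt)$.

Next, replace $c_{d(\beta)}$ by $c_\epsilon$ in \eqref{eq:product}. The result is the twisted quantum product of \cite{CG}. It is commutative and associative, its unit is $1$, and it is compatible with the pairing $\int_Xa\,b\,c_\epsilon(\cQ)$. We have just shown that its coefficient of $q^\beta$ has degree at most $d(\beta)$ in $\epsilon$. Since $d$ is additive in $\beta$, we may take leading coefficients in each of these identities. So $\star_\tau$ has the same properties on $H^*(X)$, with respect to the degenerate pairing $(\ ,\ )$.

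The invariants that make up $(a\star_\tau b,c)$ are symmetric in all the markings. They vanish when the insertion at the marking $0$ is annihilated by $c_{\nu(E)}(\cQ)$, and hence when any insertion is. This proves the statements about descent. Finally, if $M$ is realized and (B3) holds, then $\operatorname{Ann}(e(\cQ))$ is the kernel of $i^*$. The argument in Section 5.2 identifies the product with that of $W$.
\end{proof}

\subsection{Example: multiple covers of a boundary curve}
Let $W=\Mbar_{0,n}$ with $n\geq5$, and let $S\in\cB$ be a triangle. Then $D_S\cap W$ is a boundary divisor $\Mbar_{0,4}\times\Mbar_{0,n-2}$. Let $\ell$ be the class of the factor $\Mbar_{0,4}$. It satisfies
\[
\ell(x_S)=-1,\qquad \ell(x_{\{e\}})=1\quad\text{for }e\in S,
\]
and it has degree zero on the other toric divisors. So $\ell(h_S)=1$, while $\ell(h_{S'})=0$ for $S'\neq S$. The classes $h_{S'}$ are nef and span $H^2(X)$. Hence the multiples of $\ell$ form a face of the effective semigroup, and we may set all other $q^\beta$ to zero.

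For $m\geq1$, formula \eqref{eq:Ibeta} becomes
\[
I_{m\ell}=\frac{\prod_{k=0}^{m-1}(x_S-kz)\prod_{k=1}^m\big(1+\epsilon(h_S+kz)\big)}{\prod_{e\in S}\prod_{k=1}^m(x_{\{e\}}+kz)},
\]
and $d(m\ell)=m$. The series $zI_{m\ell}$ involves only negative powers of $z$. So $\mu(0)=0$ on this face, and $K_{m\ell}(0)=zI_{m\ell}$.

For $e\in S$, the relation $h_{\{e\}}=0$ writes $h_S$ as the sum of the $x_{S'}$ with $e\in S'$ and $S'\not\supseteq S$. Only the term $S'=\{e\}$ has nonzero product with $x_S$. Therefore $x_Sx_{\{e\}}=x_Sh_S$, and Theorem \ref{thm:main} gives
\[
J^W_{m\ell}(0)=z\;i^*\frac{\prod_{k=0}^{m-1}(x_S-kz)}{\prod_{k=1}^m(h_S+kz)^2}.
\]
This agrees with the local geometry of $\ell$: it is the fiber of a $\PP^1$-bundle whose total space is a divisor, and the normal bundle of this divisor has degree $-1$ on it.

\end{document}
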